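\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dev}{dev}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Piecewise flat approximation of the Ricci flow in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
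We study two ordinary differential equations for the edge lengths of a piecewise flat manifold, and we prove that their solutions converge to the Ricci flow under refinement. The results hold in every dimension, on shape-regular and quasi-uniform triangulations without further angle conditions, and on every compact time interval on which the Ricci flow is smooth. In the first equation, the velocity of an edge is a linear combination of a bounded number of nearby angle defects, and the error is $O(h\log h^{-1})$. The second is Ollivier's discrete Ricci flow, driven by the coarse Ricci curvature of the piecewise flat manifold. We show that, up to a motion of the vertices, both equations linearize to essentially the same averaging operator on the Regge finite element space. This operator damps oscillations at the scale of the mesh, and it leads to a discrete version of DeTurck's trick.
\end{abstract}

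\section{Introduction}

The Ricci flow $\partial_t g=-2\Ric(g)$ is a basic tool for deforming Riemannian metrics~\cite{Ham}, and a list of edge lengths on a triangulation is one of the simplest finite descriptions of a metric~\cite{Regge}. It is natural to look for an evolution equation for edge lengths whose solutions approximate the Ricci flow. In dimensions three and higher, several candidates have been proposed, but as far as we know none has been proved to converge. In this paper we prove convergence for two such equations, in every dimension $n\ge2$.

The data available to such an equation are as follows. Edge lengths determine a flat metric on each simplex, and these metrics fit together to form a piecewise constant \emph{Regge metric}. Its curvature is concentrated on the $(n-2)$-simplices $S$, called \emph{hinges}. It is measured by the \emph{angle defect} $\Theta_S$, which is $2\pi$ minus the sum of the dihedral angles at $S$. Much is known about how the curvature of Regge metrics approximates that of a given smooth metric~\cite{CMS,BG,GN,GNSW}. These are consistency results, and for a flow one also needs stability. The Ricci flow is only weakly parabolic, and an unstructured mesh of size $h$ supports oscillations of the edge lengths that have no smooth counterpart. Consistency does not prevent them from growing at a rate of order $h^{-2}$.

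Our first aim is to construct a local flow that is stable on every shape-regular, quasi-uniform family of meshes. We call it the \emph{defect flow}. It moves each edge length by a combination of the angle defects in a stencil whose cardinality is bounded independently of $h$. We show that the edge lengths, and the curvature tensor computed from them, converge uniformly at the rate $h\log h^{-1}$.

Our second aim is to analyze the flow proposed by Ollivier~\cite[Problem N]{Oll2}, in which distances shrink at a rate given by their coarse Ricci curvature~\cite{Oll1}. Ollivier asked what can be said about this evolution, allowing the underlying random walk to change with the metric. On graphs, the flow is used in network analysis~\cite{NLLG}, and its well-posedness has been studied~\cite{BLLWY}. For a fixed manifold, the coarse curvature of approximating graphs converges to the Ricci curvature~\cite{HLTK,GW}, and a related flow of smooth metrics is tangent to the Ricci flow at time zero~\cite{GM}. We use the random walk on metric balls of radius $\eps\gg h$ in the evolving piecewise flat manifold, and we show that the resulting flow converges to the Ricci flow.

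The starting point is an idea of Berchenko-Kogan and Gawlik~\cite{BG}, who built on work of Christiansen~\cite{Chr} and Gawlik~\cite{Gaw}. They differentiate the distributional curvature along a path of Regge metrics and find the classical linearized curvature, taken in the sense of distributions. All derivatives can then be moved from the metric perturbation $\sigma$ to a test function. We choose the test function to have the singularity of a Green's function. Its Laplacian contains a Dirac mass, which returns $\sigma$ itself. As a result, a certain weighted sum of linearized angle defects is \emph{exactly} a multiple of
\[
(\text{average of $\sigma$ over a ball})-\sigma+(\text{a motion of the vertices}).
\]
The term $-\sigma$ damps oscillations, whatever the mesh. A separate calculation shows that the coarse Ricci curvature has a linearization of the same form. We remove the last term by moving the points at which the discrete and smooth metrics are compared. This is a discrete form of DeTurck's trick~\cite{DeT}. Moving comparison points were used for mean curvature flow by Bai and Li~\cite{BL}.

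The closest earlier convergence theorem that we know of is due to Gao, Gawlik, and Li~\cite{GGL}. It concerns a Regge finite element method in dimension two, in which the Gaussian curvature is an additional unknown. The combinatorial flows in~\cite{CL,Gli} stay within a discrete conformal class. In higher dimensions, the simplicial Ricci flows of Miller, McDonald, Alsing, Gu, and Yau~\cite{MMAGY} and of Conboye and Miller~\cite{CM}, and the finite element method of Fritz~\cite{Fri}, are supported by examples and computations. Our theorem does not cover those schemes or Ollivier's flow on graphs, and it does not continue the flow past a singularity.

Section~\ref{sec:flat} contains the calculations on a flat background. We define the two flows in Section~\ref{sec:flows}, linearize them in Section~\ref{sec:lin}, and prove convergence in Section~\ref{sec:conv}. A kernel estimate is deferred to Appendix~\ref{sec:app}.

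\section{Perturbations of the Euclidean metric}\label{sec:flat}

\paragraph{Notation.}
We write $\delta$ for the Euclidean metric, $B_r$ for the ball of radius $r$ about the origin, and $\df u$ for the symmetric gradient of a vector field $u$. Besides the mesh size $h$, we use a large parameter $L$, and we set
\[
\eps=Lh,\qquad \mu=\frac{2(n+2)}{\eps^2},\qquad \eta=\frac{\log L}{L}.
\]
We always assume that $\eps$ is small. For a function $\phi$ on $\R^n$, we put $\phi_\eps=\eps^{-n}\phi(\cdot/\eps)$. Constants denoted $C$, or implicit in $O(\cdot)$, are independent of $h$ and $L$. Constants denoted $C_L$ may depend on $L$.

A Euclidean triangulation is \emph{$C_1$-regular} if each $n$-simplex has diameter at most $C_1h$ and inradius at least $h/C_1$. In this section, $\mathcal T$ is a $C_1$-regular triangulation of a neighborhood of a fixed ball $B_{r_1}$, and $L\ge 2C_1$. An unadorned norm $\|\cdot\|$ is the supremum norm on $B_{10\eps}$.

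We identify the edge $e$ from $x_i$ to $x_j$ with the vector $x_j-x_i$. The \emph{edge value} of a symmetric $(0,2)$-tensor field $\sigma$ is
\[
\sigma_e=\int_0^1\sigma(x_i+se)(e,e)\,ds.
\]
The Regge space $\Sigma_h$ consists of the piecewise constant symmetric tensor fields whose pullback to each facet is single-valued. Edge values are coordinates on $\Sigma_h$, and $|\sigma|\le Ch^{-2}\max_{e\subset T}|\sigma_e|$ on each $n$-simplex $T$. For smooth $\sigma$, let $\Pi\sigma\in\Sigma_h$ have the same edge values as $\sigma$. Then
\begin{equation}\label{interp}
\|\Pi\sigma-\sigma\|_{L^\infty(T)}\le Ch\|\nabla\sigma\|_{L^\infty(T)},\qquad \Pi\df u=\df Iu,
\end{equation}
where $I$ is piecewise linear interpolation.

The linearized curvature operators at $\delta$ are
\begin{align}
\Rm'(\sigma)(X,Y,X,Y)&=\partial_X\partial_Y\sigma(X,Y)-\tfrac12\partial_X^2\sigma(Y,Y)-\tfrac12\partial_Y^2\sigma(X,X),\nonumber\\
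-2\Ric'(\sigma)&=\Delta\sigma-2\df\left(\dv\sigma-\tfrac12\nabla\Tr\sigma\right).\label{ric}
\end{align}
They annihilate symmetric gradients. For $\sigma\in\Sigma_h$, let $\Theta'_S(\sigma)$ be the derivative of $\Theta_S(\delta+s\sigma)$ at $s=0$. We write $\pi_S$ for the orthogonal projection onto the plane normal to $S$, $\omega_S$ for the area form of that plane, and $\delta_S$ for the surface measure on $S$.

\paragraph{Outline.}
We first express the linearized curvature of a Regge field through its angle defects. Then we introduce an averaging operator and relate it to the angle defects.

\subsection{Angle defects}

The following identity is due to Christiansen~\cite{Chr} for $n=3$; see~\cite{GNSW} for general $n$. We include its reduction to the two-dimensional case.

\begin{proposition}\label{prop:defect}
For $\sigma\in\Sigma_h$, we have $\Rm'(\sigma)=\sum_S\Theta_S'(\sigma)\,\omega_S\otimes\omega_S\,\delta_S$ as distributions on $B_{r_1}$.
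\end{proposition}

\begin{proof}
For $n=2$ the assertion is $\frac12\dv\dv(\sigma-\delta\Tr\sigma)=\sum_S\Theta_S'(\sigma)\delta_S$, which is~\cite[Theorem 4.1]{BG} at the Euclidean metric. Now let $n$ be arbitrary. Across a facet with normal $\nu$, the jump of $\sigma$ is the symmetric product of $\nu$ with a vector. Near the interior of the facet, $\sigma$ is therefore the symmetric gradient of a continuous piecewise linear field, and both sides vanish.

Near an interior point of a hinge $S$, use coordinates $y\in\R^2$ normal to $S$ and $z\in\R^{n-2}$ along $S$. The field $\sigma$ is independent of $z$, and its $zz$ block is constant. Its mixed block is $2\df\sum_a\sigma(y,\partial_{z^a})\partial_{z^a}$, and the vector field in this expression is continuous. Only the $yy$ block contributes to $\Rm'(\sigma)$. It is also the only block that changes the dihedral angles to first order. So the two-dimensional case applies.

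The difference of the two sides is thus supported on simplices of codimension at least $3$. If it is nonzero, choose a simplex of least codimension $m$ whose relative interior meets the support. Near that interior, the difference is supported on the simplex, invariant under translations along it, and homogeneous of degree $-2$. This is impossible, since the Dirac mass in $\R^m$ and its derivatives have degree at most $-m\le-3$.
\end{proof}

For an algebraic curvature tensor $R$, let $\sigma_R(x)(v,v)=-\frac13R(x,v,x,v)$, so that $\Rm'(\sigma_R)=R$. We call
\[
\Theta^R_S=\Theta_S'(\Pi\sigma_R)
\]
the \emph{defect pattern} of $R$. If $q$ is any quadratic polynomial field with $\Rm'(q)=R$, then $q-\sigma_R$ is a symmetric gradient by Saint-Venant's theorem. Hence~(\ref{interp}) and Proposition~\ref{prop:defect} give
\begin{equation}\label{pattern}
\Theta'_S(\Pi q)=\Theta_S^R.
\end{equation}

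\subsection{Averaging}

Let $\chi=|B_1|^{-1}1_{B_1}$, and let
\[
G(y)=\frac{2(n+2)}{n|B_1|}\int_{|y|}^1(r^{1-n}-r)\,dr\quad\text{for }|y|\le1,\qquad G(y)=0\quad\text{otherwise}.
\]
Then $G\ge0$ and
\begin{equation}\label{green}
\Delta G_\eps=\mu(\chi_\eps-\delta_0),
\end{equation}
where $\delta_0$ is the Dirac mass. Testing with $|y|^2$ shows that $\int G=1$. We consider two kernels, which map symmetric matrices to vectors and vanish outside $B_1$:
\[
k^D(y)\sigma=\left(\sigma-\tfrac12\delta\Tr\sigma\right)\nabla G(y),\qquad
k^O(y)\sigma=\frac{n+2}{|B_1|}\left(\Tr\sigma-\frac{\sigma(y,y)}{|y|^{n+2}}\right)y.
\]
Both are odd and $O(n)$-equivariant, and both satisfy
\begin{equation}\label{kbound}
|k(y)|+|y||\nabla k(y)|\le C|y|^{1-n},\qquad 0<|y|<1.
\end{equation}
Fix an edge $e$ from $x_i=0$ to $x_j$. For either kernel, and for $\sigma$ a sum of a smooth field and a Regge field, define
\begin{align}
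\xi[\sigma](x)&=\eps^{-1}\int k(y)\,\sigma(x+\eps y)\,dy,\nonumber\\
\A_e\sigma&=\mu\big((\chi_\eps*\sigma)_e-\sigma_e\big)+2e\cdot\big(\xi[\sigma](x_j)-\xi[\sigma](x_i)\big).\label{A}
\end{align}
The last term is the rate of change of $|e|^2$ when the vertices move with velocity $\xi[\sigma]$. We write $\A^D_e$ or $\A^O_e$ when the kernel matters.

\begin{lemma}\label{lem:A}
The field $\xi[\sigma]$ is continuous, and on $B_\eps$ we have
\begin{equation}\label{rough}
|\xi[\sigma]|\le\frac C\eps\|\sigma\|,\quad
|\xi[\sigma](x_j)-\xi[\sigma](x_i)|\le C\mu h\log L\,\|\sigma\|,\quad
|\A_e\sigma|\le C\mu h^2\log L\,\|\sigma\|.
\end{equation}
If $\sigma$ is smooth, then
\begin{equation}\label{smooth}
|\xi[\sigma]|\le C\|\nabla\sigma\|,\quad |\nabla\xi[\sigma]|\le C\|\nabla^2\sigma\|,\quad
|\A_e\sigma+2\Ric'(\sigma)(0)(e,e)|\le C\eps h^2\|\nabla^3\sigma\|.
\end{equation}
If also $\nabla\sigma(0)=0$, then
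\begin{equation}\label{alias}
|\A_e(\Pi\sigma-\sigma)|\le C\eta h^2\|\nabla^2\sigma\|.
\end{equation}
\end{lemma}

\begin{proof}
By~(\ref{kbound}), $k$ is integrable and $\int|k(y+a)-k(y)|\,dy\le C|a|\log|a|^{-1}$ for $|a|\le\frac12$. This gives continuity and~(\ref{rough}). The first two bounds in~(\ref{smooth}) follow from $\int k=0$.

If $\sigma$ is a polynomial of degree at most $2$, we claim that $\xi[\sigma]=\frac12\nabla\Tr\sigma-\dv\sigma$. Since $k$ is odd, only the linear term of the Taylor expansion about $x$ contributes. For $k^D$, the claim follows by integration by parts. For $k^O$, recall that the mean of $y_ay_b$ over $B_1$ is $\delta_{ab}/(n+2)$, and the mean of $y_ay_by_cy_d$ over the unit sphere is $(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/(n(n+2))$. The two terms of $k^O$ therefore contribute $\nabla\Tr\sigma$ and $-\frac12\nabla\Tr\sigma-\dv\sigma$, as required.

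For smooth $\sigma$, (\ref{green}) gives $\A_e\sigma=(G_\eps*\Delta\sigma+2\df\xi[\sigma])_e$. This is bounded by $Ch^2\|\nabla^2\sigma\|$. By~(\ref{ric}) and the claim, it equals $-2\Ric'(\sigma)(e,e)$ for quadratic $\sigma$. Taylor's theorem gives the last bound in~(\ref{smooth}). Finally, $\A_e$ only involves values on $B_{2\eps}$, where $|\Pi\sigma-\sigma|\le Ch\eps\|\nabla^2\sigma\|$ if $\nabla\sigma(0)=0$. So~(\ref{alias}) follows from~(\ref{rough}).
\end{proof}

We now come to the identity described in the introduction. Define
\begin{equation}\label{weights}
w_{eS}=|\pi_Se|^2\int_0^1\int_SG_\eps(se-y)\,dy\,ds,
\end{equation}
with $w_{eS}=0$ if $\pi_Se=0$.

\begin{proposition}\label{prop:identity}
For $\sigma\in\Sigma_h$, we have $-2\sum_Sw_{eS}\Theta_S'(\sigma)=\A_e^D\sigma$.
\end{proposition}

\begin{proof}
Take the trace in Proposition~\ref{prop:defect} and convolve with $G_\eps$. By~(\ref{ric}) and~(\ref{green}),
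\[
-2\sum_S\Theta_S'(\sigma)|\pi_Se|^2\,G_\eps*\delta_S=\mu(\chi_\eps*\sigma-\sigma)(e,e)+2e\cdot\partial_e\xi[\sigma]
\]
as distributions near $e$. All terms are locally integrable, so we may integrate along the translated edge $e+z$ for almost every small $z$. Let $z\to0$. The right-hand side tends to $\A^D_e\sigma$, because $\xi[\sigma]$ is continuous and $\sigma(e,e)=\sigma_e$ on every simplex containing $e$. On the left, $G_\eps*\delta_S$ is continuous off $S$ and grows at most logarithmically at the affine hull of $S$. If $\pi_Se\neq0$, it is therefore uniformly integrable along the edges $e+z$, and we may pass to the limit.
\end{proof}

\section{Discrete Ricci flows}\label{sec:flows}

Let $\mathcal T_h$ be a triangulation of a closed $n$-manifold, with each edge oriented arbitrarily. Let $\ell=(\ell_e)$ be edge lengths for which every simplex is a nondegenerate Euclidean simplex. Both flows have the form
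\begin{equation}\label{flow}
\frac{d}{dt}\ell_e^2=F_e(\ell).
\end{equation}

\paragraph{Defect flow.}
For each edge $e$, fix an $n$-simplex $T_e\supset e$. The \emph{stencil} of $e$ consists of the $n$-simplices that can be reached from $T_e$ by crossing at most $L^2$ facets. For each vertex of the stencil, fix a shortest such chain ending in a simplex that contains the vertex. These choices are combinatorial and are made once.

Place $T_e$ isometrically in $\R^n$ with the initial point of $e$ at the origin. Unfolding the chosen chains assigns a position to every vertex of the stencil. We call the result the \emph{layout}. When the angle defects are small, the layout is a Euclidean triangulation, and we compute $w_{eS}$, $\omega_S$, and $\Theta_S^R$ from it. Sums over $S$ run over its interior hinges.

Fix a radial function $\phi\in C_c^\infty(B_1)$ with integral $1$. The \emph{fitted curvature} $R_e$ is the algebraic curvature tensor that solves the square linear system
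\begin{equation}\label{fit}
\sum_S\left(\Theta_S(\ell)-\Theta_S^{R_e}\right)\omega_S\otimes\omega_S\int_S\phi_\eps=0.
\end{equation}

\begin{definition}\label{def:D}
The \emph{defect flow} is~(\ref{flow}) with
\[
F^D_e(\ell)=-2\Ric(R_e)(e,e)-2\sum_Sw_{eS}\left(\Theta_S(\ell)-\Theta_S^{R_e}\right),
\]
where $\Ric(R_e)$ is the Ricci contraction of $R_e$. It is defined on the open set of edge lengths for which all layouts are embedded and all systems~(\ref{fit}) are nonsingular.
\end{definition}

The weighted sum of angle defects provides stability. The fit makes the formula consistent without requiring $L\to\infty$.

\paragraph{Ollivier flow.}
Let $d_\ell$ be the distance function of the piecewise flat manifold. For a vertex $i$, let $m_i$ be the normalized volume measure on the $d_\ell$-ball of radius $\eps$ about $i$. Let $W_1(m_i,m_j)$ be the least expected distance between two random points with laws $m_i$ and $m_j$. The coarse Ricci curvature~\cite{Oll1} of the edge $e$ from $i$ to $j$ is
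\[
\kappa_e=1-\frac{W_1(m_i,m_j)}{d_\ell(i,j)}.
\]

\begin{definition}
The \emph{Ollivier flow} is $\dot\ell_e=-\mu\kappa_e\ell_e$. Equivalently, it is~(\ref{flow}) with $F^O_e(\ell)=-2\mu\kappa_e\ell_e^2$.
\end{definition}

Metric spheres have zero volume, so $F^O$ is continuous and local solutions exist.

\section{Linearization of the discrete flows}\label{sec:lin}

We now show that both velocities are governed by $\A_e$. Throughout this section, we assume that the piecewise flat manifold contains a subcomplex of the form $(\mathcal T,\delta+\sigma)$, where $\mathcal T$ and $e$ are as in Section~\ref{sec:flat} and
\begin{equation}\label{model}
\sigma\in\Sigma_h,\qquad |\sigma(x)|\le C_1(\eps+|x|)^2.
\end{equation}

\begin{theorem}\label{thm:lin}
Let $L$ be sufficiently large, depending on $n$ and $C_1$.
\begin{enumerate}
\item If $h$ is sufficiently small, depending on $L$, then $F_e^D$ is defined and Lipschitz near $\ell$, and
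\[
|F^D_e(\ell)-\A_e^D\sigma-\B_e\sigma|\le C_Lh^4.
\]
Here $\B_e$ is a linear functional on $\Sigma_h$ such that $|\B_e\sigma|\le C\eta\mu h^2\|\sigma\|_{L^\infty(B_\eps)}$, and such that $(\A^D_e+\B_e)\Pi q=\A^D_eq$ for every quadratic polynomial field $q$.
\item If $L^3\eps^2\le1$, then
\[
|F_e^O(\ell)-\A_e^O\sigma|\le Ch^2\left(L^3\eps^2+(L\eps^2)^{2/3}\right).
\]
\end{enumerate}
\end{theorem}

To treat both flows at once, we set
\[
\mathcal E=C_Lh^2\quad\text{for the defect flow},\qquad \mathcal E=\eta+L^3\eps^2+(L\eps^2)^{2/3}\quad\text{for the Ollivier flow}.
\]

\begin{corollary}\label{cor:lin}
Suppose in addition that $\sigma=\Pi\bar\sigma+\rho$, where $\rho\in\Sigma_h$ and $\bar\sigma$ is smooth, with $\bar\sigma(0)=0$, $\nabla\bar\sigma(0)=0$, and $\|\nabla^2\bar\sigma\|\le C_1$. Then, for either flow,
\[
|F_e(\ell)-\A_e(\bar\sigma+\rho)|\le Ch^2\left(\eta\mu\|\rho\|+\eta\eps\|\nabla^3\bar\sigma\|+\mathcal E\right).
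\]
\end{corollary}

\begin{proof}
For the Ollivier flow, use~(\ref{alias}). For the defect flow, let $\tilde\sigma$ be $\bar\sigma$ minus its quadratic Taylor polynomial. Then
\[
(\A_e+\B_e)\sigma-\A_e(\bar\sigma+\rho)=\A_e(\Pi\tilde\sigma-\tilde\sigma)+\B_e\Pi\tilde\sigma+\B_e\rho.
\]
Apply~(\ref{alias}) and the bound on $\B_e$, noting that $\mu\|\tilde\sigma\|+\|\nabla^2\tilde\sigma\|\le C\eps\|\nabla^3\bar\sigma\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lin} for the defect flow}

First replace the layout by $\mathcal T$, and $\Theta_S(\ell)$ by $\Theta'_S(\sigma)$. By Proposition~\ref{prop:defect}, the system~(\ref{fit}) becomes
\[
\langle\Rm'(\Pi\sigma_R),\phi_\eps\rangle=\langle\Rm'(\sigma),\phi_\eps\rangle.
\]
Move both derivatives onto $\phi_\eps$. The right-hand side is then bounded by $C\mu\|\sigma\|_{L^\infty(B_\eps)}$. The left-hand side is $R+O(|R|/L)$, since $|\Pi\sigma_R-\sigma_R|\le Ch\eps|R|$ on $B_\eps$. For large $L$ there is thus a unique solution $R=R'(\sigma)$. Using~(\ref{pattern}), we get
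\begin{equation}\label{Rprime}
|R'(\sigma)|\le C\mu\|\sigma\|_{L^\infty(B_\eps)},\qquad R'(\Pi q)=\Rm'(q)\quad\text{for quadratic }q.
\end{equation}
By Proposition~\ref{prop:identity} and~(\ref{smooth}), the formula in Definition~\ref{def:D} now equals $\A^D_e\sigma+\B_e\sigma$, where
\[
\B_e\sigma=\A^D_e(\sigma_R-\Pi\sigma_R),\qquad R=R'(\sigma).
\]
The bound on $\B_e$ follows from~(\ref{alias}) and~(\ref{Rprime}). If $\sigma=\Pi q$, the sum in Definition~\ref{def:D} vanishes by~(\ref{pattern}), and the first term is $\A_e^Dq$.

It remains to undo the two replacements. A segment of length $O(\eps)$ meets $O(L)$ simplices, so the stencil covers $B_{3\eps}$ for large $L$. On the stencil, $|\sigma|\le C_Lh^2$. Hence $|\Theta_S(\ell)|\le C_Lh^2$ and $|\Theta_S(\ell)-\Theta_S'(\sigma)|\le C_Lh^4$. After an orthogonal transformation, the vertices of the layout lie within $C_Lh^3$ of those of $\mathcal T$.

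Now $F_e^D$ and $h^2R_e$ are linear in the angle defects, with coefficients that depend only on $L$ and on the vertex positions divided by $h$. It suffices to show that these coefficients are Lipschitz, with constant $C_L$. This is clear except for the weights~(\ref{weights}). These vanish if $e\subset S$, and their integrands are nonsingular if $e\cap S=\emptyset$. Otherwise $e$ and $S$ share exactly one vertex. Parametrize $e\times S$ by the barycentric coordinates $\lambda\in\R^{n-1}$ of the remaining vertices. The piecewise linear hat functions are $C/h$-Lipschitz, so the argument of $G_\eps$ has length at least $h|\lambda|/C$. Its derivative with respect to a vertex position is $O(|\lambda|)$. After scaling, the differentiated integrand is bounded by $C_L|\lambda|^{2-n}$, which is integrable. This completes the proof, and it also shows that
\begin{equation}\label{Re}
|R_e-R'(\sigma)|\le C_Lh^2.
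\end{equation}

\subsection{Proof of Theorem~\ref{thm:lin} for the Ollivier flow}

Put $s=\eps^2$, so that $\|\sigma\|\le Cs$ and $Ls\le L^{-2}$. Put $\tau=e/|e|$. Shortest paths between points of $B_{3\eps}$ stay in $B_{10\eps}$. Let $b_i$ be the Euclidean barycenter of $m_i$ minus $x_i$, and define $b_j$ in the same way.

\paragraph{Distances.}
For $x\in\{x_i,x_j\}$, unit vectors $\theta$, and $y\perp\tau$, define almost everywhere on $B_{10\eps}$
\[
u(x+r\theta)=r+\frac12\int_0^r\sigma(x+r'\theta)(\theta,\theta)\,dr',\qquad
v(y+r\tau)=r+\frac12\int_0^r\sigma(y+r'\tau)(\tau,\tau)\,dr'.
\]
Across a facet with unit normal $\nu$, the function $\sigma(\tau,\tau)$ jumps by $O(s|\nu\cdot\tau|)$, because the tangential part of $\sigma$ is continuous. Its distributional gradient is the sum of these jumps times $\nu$ times surface measure. Integrating in the direction $\tau$ divides each jump by $|\nu\cdot\tau|$, and a segment crosses $O(L)$ facets. So $v$ has a Lipschitz representative whose derivatives orthogonal to $\tau$ are $O(Ls)$. Since $\partial_\tau v=1+\frac12\sigma(\tau,\tau)$, we obtain
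\[
|dv|^2_{\delta+\sigma}=|\nabla v|^2-\sigma(\nabla v,\nabla v)+O(s^2)=1+O(L^2s^2).
\]
The same argument applies to $u$ in polar coordinates. Each crossing contributes $O(sr)$ to the angular derivative, and so does the variation of $\theta$ in the integrand. Thus $u$ and $v$ are $(1+CL^2s^2)$-Lipschitz for $d_\ell$ on $B_{3\eps}$. The straight segment from $x$ to $y$ has length at most $u(y)$, so
\begin{equation}\label{dist}
d_\ell(x,y)=u(y)\left(1+O(L^2s^2)\right).
\end{equation}
Taking $x=x_i$ and letting $y\to x_j$, we see that both $d_\ell(i,j)$ and $\ell_e$ equal
\begin{equation}\label{edgelength}
|e|+\frac{\sigma_e}{2|e|}+O(L^2s^2h).
\end{equation}

\paragraph{Barycenters.}
By~(\ref{dist}), in almost every direction $\theta$ the ball about $x_i$ has inner and outer radius
\[
\eps-\frac12\int_0^\eps\sigma(x_i+r\theta)(\theta,\theta)\,dr+O(L^2s^2\eps).
\]
The volume density is $1+\frac12\Tr\sigma+O(s^2)$. Therefore
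\begin{align}
b_i&=\frac1{2|B_\eps|}\left(\int_{B_\eps}y\Tr\sigma(x_i+y)\,dy-\eps^n\int_{S^{n-1}}\int_0^\eps\theta\,\sigma(x_i+r\theta)(\theta,\theta)\,dr\,d\theta\right)+O(L^2s^2\eps)\nonumber\\
&=\mu^{-1}\xi[\sigma](x_i)+O(L^3s^2h),\label{bary}
\end{align}
where $\xi$ is formed with $k^O$. The same holds for $b_j$, and both are $O(s\eps)$.

\paragraph{Transport.}
We claim that
\begin{equation}\label{W1}
W_1(m_i,m_j)=|e|+\tau\cdot(b_j-b_i)+\frac{(\chi_\eps*\sigma)_e}{2|e|}+O\left(L^2s^2h+(Ls)^{2/3}sh\right).
\end{equation}
For the lower bound, integrate $v$ against $m_j-m_i$. The linear part of $v$ gives the first two terms. The remaining part is $O(s\eps)$, and $m_i$, $m_j$ differ by $O(s)$ in total variation from the uniform measures on the Euclidean balls. That part therefore gives the third term, with error $O(s^2\eps)$. Now divide by the Lipschitz constant of $v$.

For the upper bound, we first show that $m_i$ is within $Cs\eps$ of the uniform measure on $x_i+B_\eps$ in the quadratic Wasserstein distance. Monotone rearrangement along each ray moves points by $O(s\eps)$ and turns $m_i$ into a measure on $x_i+B_\eps$ with relative density $1+\beta$, where $|\beta|\le Cs$. Solve the Neumann problem $\Delta\varphi=\beta$ on this ball. By the Poincar\'e inequality, the mean of $|\nabla\varphi|^2$ is at most $Cs^2\eps^2$. The relative densities $1+(1-t)\beta\ge\frac12$ satisfy the continuity equation with flux $\nabla\varphi$. The squared Wasserstein distance is at most the kinetic energy of such a path~\cite{BB}, which gives the asserted bound.

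Consequently, there are random vectors $Y,U_i,U_j$ such that $Y$ is uniform on $B_\eps$, the points $x_i+Y+U_i$ and $x_j+Y+U_j$ have laws $m_i$ and $m_j$, and $\mathbb E(|U_i|^2+|U_j|^2)\le Cs^2\eps^2$. Let $D=U_j-U_i$. Since $\sqrt Q\le(Q+|e|^2)/(2|e|)$, the segment between the two points has length at most
\[
|e|+\tau\cdot D+\frac{|D|^2}{2|e|}+\frac1{2|e|}\int_0^1\sigma(Y+te+U_i+tD)(e+D,e+D)\,dt.
\]
Take expectations. We have $\mathbb ED=b_j-b_i$, and the third term contributes $O(L^2s^2h)$. Replacing $(e+D,e+D)$ by $(e,e)$ costs no more than that. Next, let $\vartheta=(Ls)^{2/3}$. The argument of $\sigma$ lies in the same simplex as $Y+te$, unless $Y+te$ is within $\vartheta h$ of a facet or $|U_i|+|U_j|\ge\vartheta h$. These events have probability $O(\vartheta+L^2s^2/\vartheta^2)=O(\vartheta)$. So replacing the argument by $Y+te$ costs $O(\vartheta sh)$, and~(\ref{W1}) follows.

Finally, insert~(\ref{edgelength}), (\ref{bary}), and~(\ref{W1}) into $F_e^O=2\mu\ell_e^2\,(W_1-d_\ell(i,j))/d_\ell(i,j)$, and use $\mu s=2(n+2)$. This proves Theorem~\ref{thm:lin}.

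\section{Convergence}\label{sec:conv}

Let $g(t)$, $0\le t\le t_*$, be a smooth Ricci flow on a closed manifold $M$ of dimension $n\ge2$. Let $\{\mathcal T_h\}$ be triangulations of $M$ with vertices $z_i$. We assume that they are shape-regular and quasi-uniform in the following sense. There are constants $r_0$ and $C_0$ such that, in $g(0)$-normal coordinates about any point, replacing each simplex with vertices in $B_{2r_0}$ by the straight simplex with the same vertices gives a $C_0$-regular triangulation of a neighborhood of $B_{r_0}$. Sufficiently fine standard subdivisions of any smooth triangulation have this property; see~\cite[Chapter II]{Mun}. From now on, constants may depend on $g$, $t_*$, $r_0$, and $C_0$.

We start each flow from $\ell_e(0)=d_{g(0)}(z_i,z_j)$, where $e$ joins $i$ to $j$, and we measure the error by
\[
\operatorname{err}(t)=\max_e\left|\frac{\ell_e(t)}{d_{g(t)}(z_i,z_j)}-1\right|.
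\]

\begin{theorem}\label{thm:conv}
The following statements hold.
\begin{enumerate}
\item There is an $L_0$ such that, for every fixed $L\ge L_0$ and all sufficiently small $h$, the defect flow has a unique solution on $[0,t_*]$, and
\[
\operatorname{err}(t)+\max_e|R_e(t)-\Rm(g(t))(z_i)|\le C_Lh\log h^{-1}.
\]
Here $\Rm(g(t))(z_i)$ is expressed in a suitable orthonormal frame.
\item Let $\eps=h^\alpha$ with $\frac35<\alpha<1$. For all sufficiently small $h$, every solution of the Ollivier flow extends to $[0,t_*]$ and satisfies
\[
\operatorname{err}(t)\le C\left(h^{1-\alpha}+h^{5\alpha-3}\right)(\log h^{-1})^2.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
If the $\mathcal T_h$ are the standard subdivisions of a fixed smooth triangulation, then the Regge metrics $g_h(t)$ with edge lengths $\ell(t)$ converge to $g(t)$ in $L^\infty(M)$, uniformly on $[0,t_*]$, at the rates above.
\end{corollary}

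Indeed, in the affine coordinates of the fixed triangulation, $g(t)$ is within $O(h)$ of a constant on each small simplex, and a constant metric is controlled by its edge values.

\begin{remark}
The threshold $L_0$ depends on the smooth flow and on the regularity of the meshes, but not on $h$. For the Ollivier flow, the choice $\alpha=\frac23$ gives the rate $h^{1/3}(\log h^{-1})^2$. We do not claim that either rate is sharp.
\end{remark}

We prove both parts together. Given a solution $\ell(t)$, we will write
\begin{equation}\label{split}
\ell_e(t)^2=d_{\gamma(t)}\big(p_i(t),p_j(t)\big)^2+\rho_e(t),\qquad\gamma=g+f.
\end{equation}
Here the $p_i(t)$ are moving points of $M$, $f(t)$ is a smooth symmetric tensor field, and $\rho$ is a residual. The points absorb the last term of~(\ref{A}), and $f$ absorbs the average. What is left for $\rho$ is pure damping. We monitor
\[
N(t)=\sup_{s\le t}\max_e\frac{\mu|\rho_e(s)|}{h^2},\qquad V(t)=\int_0^t\frac{N(s)}{\sqrt{t-s}}\,ds.
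\]
Both functions are nondecreasing.

\subsection{Construction of the splitting}

Embed $M$ in a Euclidean space, and let
\[
\dev(p)=\max_i|p_i-z_i|+h^{-1}\max_e|(p_j-z_j)-(p_i-z_i)|.
\]
We work on a time interval on which
\begin{equation}\label{boot}
\dev(p)\le a_0,\qquad\|f\|_{C^2}\le a_0,\qquad N\log h^{-1}\le1,
\end{equation}
where $a_0$ is a small constant and $C^m$ norms are taken over $M$.

\paragraph{Adapted charts.}
Fix $t$ and a vertex $i$. Let $E:\R^n\to T_{p_i}M$ be a $\gamma$-orthonormal frame, and let $\Gamma=\nabla^\gamma-\nabla^g$ at $p_i$. The \emph{adapted chart} at $p_i$ is
\[
x\mapsto\exp^{g}_{p_i}\left(Ex-\tfrac12\Gamma(Ex,Ex)\right).
\]
These charts are uniformly smooth on a ball of fixed radius. In such a chart, $\gamma=\delta+\bar\sigma$ with
\begin{equation}\label{chart}
\bar\sigma(0)=0,\qquad\nabla\bar\sigma(0)=0,\qquad|\nabla^2\bar\sigma|\le C,\qquad|\nabla^3\bar\sigma|\le C(1+\|f\|_{C^3}).
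\end{equation}
Let $x_j$ be the coordinate vector of $p_j$. Consider the piecewise affine map that sends the $g(0)$-normal coordinates of each $z_j$ to $x_j$. It differs from a smooth change of coordinates by $O(a_0+h)$ in $W^{1,\infty}$. For small $a_0$ and $h$, it is therefore bi-Lipschitz on a ball of fixed radius. So the straight simplices on the points $x_j$ form a $C_1$-regular triangulation $\mathcal T$ of a neighborhood of $B_{r_1}$, for fixed $C_1$ and $r_1$. We regard $\rho$ as the Regge field on $\mathcal T$ with edge values $\rho_e$. Then $\mu|\rho|\le CN$.

\paragraph{The points.}
We let $p_i(0)=z_i$ and
\begin{equation}\label{pdot}
\dot p_i=\xi[f+\rho](0),
\end{equation}
computed in the adapted chart at $p_i$. By equivariance, this does not depend on $E$.

\paragraph{The smooth part.}
Choose a radial $\tilde\chi\in C_c^\infty(B_1)$ with $\|\tilde\chi-\chi\|_{L^1}\le a_1$, where $a_1$ will be fixed at the end. Constants $C$ may depend on $\tilde\chi$. Let $P_t$ be the radial solution on $\R^n$ of
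\[
\partial_tP=\mu(\chi_\eps*P-P)=G_\eps*\Delta P,\qquad P_0=\tilde\chi_\eps.
\]
In Appendix~\ref{sec:app} we show that
\begin{equation}\label{kernel}
|\nabla^mP_t(y)|\le C\lambda^{-n-m}(1+|y|/\lambda)^{-n-3},\qquad\lambda=\sqrt{\eps^2+t},\quad 0\le m\le3.
\end{equation}
We transfer this kernel to $M$ as in Levi's parametrix method. For each $n$-simplex $T$, select one of its vertices, and let $p_T(s)$ be the corresponding point. Let $u_T$ be $g(s)$-normal coordinates about $p_T(s)$. In these coordinates, let $|T|$ be the volume of the straight simplex, and let $\rho_T$ be the symmetric tensor at $p_T(s)$ that has the values $\rho_e(s)$ on its edges. Extend $\rho_T$ by radial parallel transport, and multiply it by a fixed smooth radial cutoff that equals $1$ near $p_T(s)$ and is supported within the injectivity radius. Define
\begin{equation}\label{f}
f(t)=\mu\int_0^t\sum_T|T|\,(P_{t-s}\circ u_T)\,\rho_T\,ds,
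\end{equation}
where $|T|$, $u_T$, and $\rho_T$ are evaluated at time $s$.

For fixed $h$, equations~(\ref{split}), (\ref{pdot}), and~(\ref{f}) form a Volterra system for $(p,\rho)$ with locally Lipschitz nonlinearities. Picard iteration gives a $C^1$ solution with $\rho(0)=0$ and $f(0)=0$. It can be continued as long as $\ell$ exists and the inequalities~(\ref{boot}) are strict.

\subsection{Estimates}

In the next three lemmas we assume~(\ref{boot}) up to time $t$. We fix an edge $e$ from $i$ to $j$ and use the adapted chart at $p_i(t)$. The chart is held fixed when we differentiate in time.

\begin{lemma}\label{lem:f}
We have
\begin{equation}\label{fbounds}
\|f\|_{C^1}\le CV,\qquad\|f\|_{C^2}+\|\dot f\|_{C^0}\le CN\log h^{-1},\qquad\|f\|_{C^3}+\|\dot f\|_{C^1}\le CN/\eps.
\end{equation}
At every point of $e$,
\begin{equation}\label{feq}
\left|\dot f-\mu(\chi_\eps*f-f)-\mu\tilde\chi_\eps*\rho\right|\le C(V+N/L+\eps).
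\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, and put $\lambda=\sqrt{\eps^2+t-s}$, $d_T=d_{g(s)}(x,p_T(s))$, and $q_T=\lambda^{-n}(1+d_T/\lambda)^{-n-1}$. A ball of radius $r\ge h$ contains $O((r/h)^n)$ of the points $p_T$, so $\sum_T|T|q_T\le C$. Hence~(\ref{kernel}) gives
\[
\|f(t)\|_{C^m}\le C\int_0^t(\eps^2+t-s)^{-m/2}N(s)\,ds,\qquad m\le3.
\]
This proves the bounds on $f$. The derivative $\dot f$ consists of an endpoint term and an integral containing $\partial_tP=G_\eps*\Delta P$. The endpoint term is $O(N)$ in $C^0$ and $O(N/\eps)$ in $C^1$, and the integral is estimated as before. This proves~(\ref{fbounds}).

Now let $x\in e$. The endpoint term is $\mu\sum_T|T|\,\tilde\chi_\eps(u_T(x))\rho_T(x)$. On $B_{10\eps}$, the metric $g(t)$ is $\delta+O(\eps+\|f\|_{C^0})$, and parallel transport is the identity up to $O(\eps)$. So, up to $O(N(\eps+V))$, the endpoint term is a one-point quadrature on $\mathcal T$ for $\mu\tilde\chi_\eps*\rho(x)$. The quadrature error is $O(Nh/\eps)$. Both errors are allowed in~(\ref{feq}), since $N\le1$.

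It remains to treat the integrand $Z=(P_{t-s}\circ u_T)\rho_T$. On the ball of radius $\eps$ about $x$, the matrix $Du_T$ differs from a constant orthogonal matrix $Q$ by at most
\[
C\left(\|f(t)\|_{C^0}+(t-s)+d_T+\eps\right)\le C\left(V(t)+\lambda+d_T\right).
\]
The chain rule, (\ref{kernel}), and $\eps\le\lambda$ give, for $|y|\le\eps$,
\[
\mu\left|\Delta Z(x+y)-(\Delta P_{t-s})(u_T(x)+Qy)\,\rho_T(x)\right|\le CN(s)\left(\lambda^{-1}+V(t)\lambda^{-2}\right)q_T.
\]
Integrate against $G_\eps(y)$. The first term inside the absolute value becomes $\mu(\chi_\eps*Z-Z)(x)$. Since $G$ is radial, the second becomes $\partial_tZ(x)$. Multiplying by $|T|$, summing, and integrating in $s$, we obtain an error of at most $CV(1+N\log h^{-1})\le CV$.
\end{proof}

\begin{lemma}\label{lem:p}
We have $\dot x_j=\xi[f+\rho](x_j)+O(hV+h\eps N)$. Moreover,
\begin{equation}\label{devbound}
\dev(p(t))\le CN(t)\log h^{-1}.
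\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the transition map from the adapted chart at $p_j$ to the one at $p_i$. Since $\gamma$ is bounded in $C^2$, the data $(p,E,\Gamma)$ of the two charts can be chosen to differ by $O(h)$. So $|D^2\psi|\le Ch$. Since $\gamma(x_j)=\delta+O(h^2)$, we may rotate the frame at $p_j$ so that $D\psi(0)=\mathrm{Id}+O(h^2)$. Then $|D\psi-\mathrm{Id}|\le Ch\eps$ on $B_{10\eps}$.

The gradients of $\psi^*f$ and $f(x_j+\cdot)$ differ by $O(h\|f\|_{C^1}+h\eps^2\|f\|_{C^2})$. By~(\ref{smooth}), the same bound holds for $\xi[\psi^*f](0)-\xi[f](x_j)$.

In the chart at $p_j$, the residual is the pullback $(I\psi)^*\rho$ by the piecewise linear interpolant of $\psi$. The map $I\psi-x_j$ fixes the origin and differs from the identity by a map with Lipschitz constant $O(h\eps)$. By~(\ref{kbound}), this change of variables alters $k$ by $O(h\eps)$ in $L^1$. Thus $\xi[(I\psi)^*\rho](0)-\xi[\rho](x_j)=O(h\|\rho\|)$. Together with~(\ref{fbounds}), these estimates prove the first assertion.

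Lemma~\ref{lem:A} and~(\ref{fbounds}) now give $|\dot x_i|+h^{-1}|\dot x_j-\dot x_i|\le CN\log h^{-1}$. The charts are uniformly smooth, so the same bound holds for $\dot p_i$ and $\dot p_j$. Integration in time gives~(\ref{devbound}).
\end{proof}

\begin{lemma}\label{lem:rho}
There is a constant $C_2$, independent of $h$, $L$, and $\tilde\chi$, such that
\[
h^{-2}|\dot\rho_e+\mu\rho_e|\le C_2a_1N+C(\eta N+V+\eps+\mathcal E).
\]
\end{lemma}

\begin{proof}
By~(\ref{chart}), the Christoffel symbols of $\gamma$ are $O(|x|)$. For an edge $e'$ at distance $r$ from the origin, the $\gamma$-geodesic between its endpoints, parametrized on $[0,1]$, is therefore within $O(h^2(h+r))$ of the segment in $C^1$. The geodesic is a critical point of the energy, so its squared length is $\gamma_{e'}+O(h^4(h+r)^2)$. Thus the piecewise flat metric on $\mathcal T$ is $\delta+\sigma$, where
\begin{equation}\label{total}
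\sigma=\Pi\bar\sigma+\rho+\rho',\qquad|\rho'(x)|\le Ch^2(h+|x|)^2.
\end{equation}
In particular~(\ref{model}) holds, after enlarging $C_1$. We apply Corollary~\ref{cor:lin}. By~(\ref{chart}) and~(\ref{fbounds}), $\eps\|\nabla^3\bar\sigma\|\le C(\eps+N)$. By~(\ref{rough}), $|\A_e\rho'|\le Ch^2\eps$. Since $\bar\sigma=g+f-\delta$ and $\A_e\delta=0$, we obtain
\[
F_e(\ell)=\A_eg+\A_e(f+\rho)+O\left(h^2(\eta N+\eps+\mathcal E)\right).
\]
At the origin, $g-\delta=-f$ and $\nabla g=-\nabla f$, so $\Ric'(g)=\Ric(g)+O(V)$ there. Hence~(\ref{smooth}) and the Ricci flow equation give $\A_eg=\dot g_e+O(h^2(\eps+V))$. By~(\ref{A}), (\ref{feq}), and Lemma~\ref{lem:p},
\[
\A_e(f+\rho)=\dot f_e+2e\cdot(\dot x_j-\dot x_i)-\mu\rho_e+\mu\big((\chi_\eps-\tilde\chi_\eps)*\rho\big)_e+O\left(h^2(V+N/L+\eps)\right).
\]
The fourth term on the right is bounded by $C_2a_1Nh^2$.

On the other hand, the geodesic from $x_i=0$ to $x_j$ is within $O(h^3)$ of $e$ in $C^1$. By~(\ref{boot}), (\ref{fbounds}), and Lemma~\ref{lem:p}, the quantities $\dot\gamma$, $\eps\nabla\dot\gamma$, $\dot x_i$, and $\dot x_j$ are bounded. The first variation formula therefore gives
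\[
\frac d{dt}d_\gamma(p_i,p_j)^2=\dot g_e+\dot f_e+2e\cdot(\dot x_j-\dot x_i)+O(h^3).
\]
By~(\ref{split}), $\dot\rho_e$ is $F_e(\ell)$ minus this expression.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}

Choose $a_1=1/(4C_2)$. Then choose $L_0$ so that $C\eta\le\frac14$ in Lemma~\ref{lem:rho} for all $L\ge L_0$. For the Ollivier flow, $L=h^{\alpha-1}\to\infty$ and $L^3\eps^2=h^{5\alpha-3}\to0$, so the conditions on $L$ hold for small $h$.

Since $\rho(0)=0$, we have
\[
\mu\rho_e(t)=\int_0^t\mu\exp(-\mu(t-s))\,(\dot\rho_e+\mu\rho_e)(s)\,ds.
\]
Lemma~\ref{lem:rho} and the monotonicity of $N$ and $V$ give $N\le\frac12N+C(V+\eps+\mathcal E)$. That is,
\[
N(t)\le C(\eps+\mathcal E)+C\int_0^t\frac{N(s)}{\sqrt{t-s}}\,ds.
\]
Substituting this inequality into itself removes the singularity, and Gr\"onwall's inequality yields $N(t)\le C(\eps+\mathcal E)$. For the defect flow, this says $N\le C_Lh$. For the Ollivier flow, both $\eps$ and $(L\eps^2)^{2/3}$ are at most $h^{1-\alpha}$, so
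\[
N\le C\left(h^{1-\alpha}\log h^{-1}+h^{5\alpha-3}\right).
\]

In both cases $N\log h^{-1}\to0$ as $h\to0$. By~(\ref{fbounds}) and~(\ref{devbound}), all three inequalities in~(\ref{boot}) then improve by a factor of $2$ when $h$ is small. By~(\ref{total}) and Theorem~\ref{thm:lin}, $\ell(t)$ stays in a compact subset of the domain of $F$. So the solution and its splitting continue to $t_*$. The defect flow is unique because $F^D$ is locally Lipschitz along the solution.

Finally, (\ref{split}) gives
\[
\operatorname{err}(t)\le C\left(\dev(p)+\|f\|_{C^0}+N/\mu+h\right)\le C(N\log h^{-1}+h),
\]
which proves both estimates for the edge lengths. For the fitted curvature, note that $\Rm'(\bar\sigma)(0)=\Rm(\gamma)(p_i)$ by~(\ref{chart}). Hence (\ref{Rprime}), (\ref{Re}), and~(\ref{total}) give $|R_e-\Rm(\gamma)(p_i)|\le C_Lh$. The tensor $\Rm(\gamma)(p_i)$ differs from $\Rm(g)(z_i)$ by $O(\|f\|_{C^2}+\dev(p))=O(N\log h^{-1})$. This completes the proof.

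\appendix

\section{Appendix}\label{sec:app}

Here we prove~(\ref{kernel}). Let $a=\eps/\lambda\in(0,1]$. The Fourier transform of $\lambda^nP_t(\lambda\,\cdot)$ is
\[
\widehat{\tilde\chi}(a\zeta)\exp(-\Phi_a(\zeta)),\qquad\Phi_a(\zeta)=2(n+2)(a^{-2}-1)\big(1-\widehat\chi(a\zeta)\big).
\]
It suffices to show that these functions are bounded in the Schwartz space, uniformly in $a$.

The function $\widehat\chi$ is real and even, all of its derivatives are bounded, and $1-\widehat\chi(\zeta)\ge c\min(1,|\zeta|^2)$ for some $c>0$. Hence $\Phi_a\ge0$, $|\nabla\Phi_a|\le C|\zeta|$, and the higher derivatives of $\Phi_a$ are bounded uniformly in $a$. Differentiation therefore produces only factors of polynomial growth, and we need only check rapid decay.

If $a\ge\frac12$, the decay comes from $\widehat{\tilde\chi}$. If $a<\frac12$ and $|a\zeta|\le1$, then $\Phi_a\ge c|\zeta|^2$. If $a<\frac12$ and $|a\zeta|\ge1$, then $\Phi_a\ge ca^{-2}$, and every derivative of $\widehat{\tilde\chi}$ is $O(|a\zeta|^{-m})$ for each $m$. Since $a^{-m}\exp(-ca^{-2})$ is bounded, the product is $O(|\zeta|^{-m})$.

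\end{document}
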